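\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheoremstyle{colon}{\medskipamount}{\medskipamount}{}{}{\bfseries}{:}{ }{}
\theoremstyle{colon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}{Claim}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\pf}[1][Proof]{\noindent{\bf #1:}\ }
\newcommand{\epf}{\ $\blacksquare$\medskip}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\m}{\mathfrak m}
\newcommand{\ur}{\mathrm{ur}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
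\DeclareMathOperator{\ch}{ch}

\begin{document}

\begin{center}
\Large\bf Algebraic cycles on hyperk\"ahler varieties\\
over finite fields.
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
{\bf Abstract.} Let $X$ be a smooth projective reduction of a
hyperk\"ahler variety $Y$ modulo an arbitrary prime. We construct many
lifts of $X$ which are isogenous to $Y$, and deduce the Tate conjecture
for divisors on $X$ whenever $Y$ has Picard number at least two. For
$K3^{[n]}$-type it is enough that $X$ has Picard number at least two.
For this type, the case of divisors implies the Tate conjecture, the
equality of numerical and homological equivalence, and the Hodge standard
conjecture in codimension two on all powers of $X$. When $X$ is a fourfold,
we get these conjectures on $X$ in every codimension. The method also gives
a short proof of the Tate conjecture for K3 surfaces over finite fields,
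uniform in the characteristic.
\end{quote}

\section{Algebraic correspondences.}

A {\bf hyperk\"ahler variety} is a simply connected smooth complex
projective variety $Y$, of dimension $2n$, whose space of holomorphic
2-forms is spanned by a symplectic form. It is {\bf of $K3^{[n]}$-type}
if $n\geq2$ and $Y$ is a deformation of the Hilbert scheme of $n$ points
on a K3 surface. We write $q$ for the Beauville--Bogomolov form on
$H^2(Y,\Q)$ (\cite{B}). Fix an ample class $h$ and put $P=h^\perp$.
The form $q$ has signature $(2,b_2-3)$ on $P$, and
\begin{equation}\label{fujiki}
\int_Y xy\,h^{2n-2}=c\,q(x,y)\qquad(x,y\in P)
\end{equation}
with a positive rational number $c$.

\begin{definition}
An {\bf isogeny} from $Y'$ to $Y$ is an isomorphism of Hodge structures
$H^2(Y',\Q)\to H^2(Y,\Q)$ preserving $q$. A cohomology class, or a map
between cohomology groups, is {\bf algebraic} if it is given by a cycle
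with rational coefficients.
\end{definition}

Verbitsky showed that a connected moduli space of hyperk\"ahler manifolds
is connected by twistor paths, and that stable bundles with invariant Chern
classes can be carried along such paths (\cite{V}). The cycles in the next
three theorems are obtained by this method.

\begin{theorem}\label{isog}
(\cite{M3}) Every isogeny between two varieties of $K3^{[n]}$-type is
algebraic.
\end{theorem}

\begin{theorem}\label{lef}
(\cite{CM}) Varieties of $K3^{[n]}$-type satisfy the Lefschetz standard
conjecture.
\end{theorem}

Hence the K\"unneth projectors and the projectors of the Lefschetz
decomposition are algebraic on all powers of such a variety (\cite{Kl}).
By (\ref{fujiki}), so is the tensor $q^{-1}\in P\otimes P$.

Let $M$ be a smooth projective moduli space of stable sheaves on a K3
surface $\Sigma$, with Mukai vector $v$ and universal sheaf $\cF$, and let
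$\dim M=2n\geq4$. Let $\cE^i$ be the relative $Ext$ sheaves on $M\times M$
of the two pullbacks of $\cF$ to $M\times\Sigma\times M$. Then $\cE^0=0$,
the sheaf $\cE^1$ has rank $2n-2$, and $\cE^2$ is supported on the
diagonal. Put
\[
\kappa=\ch(\cE^1)\exp\bigl(-c_1(\cE^1)/(2n-2)\bigr).
\]

\begin{theorem}\label{kappa}
(i) (\cite{M1}) The K\"unneth components of $\ch(\cF)$ generate the algebra
$H^*(M,\Q)$.

(ii) (\cite{M2}; see also \cite{CM}) For every variety $Y$ of
$K3^{[n]}$-type, there are such an $M$ and a parallel transport
isomorphism $H^*(M,\Q)\cong H^*(Y,\Q)$ which takes $\kappa$ to an algebraic
class on $Y\times Y$.
\end{theorem}

We need the following consequence. The idea comes from \cite{CM}, and a
motivic version is given by Floccari and Fu (\cite{FF}).

\begin{lemma}\label{gen}
Let $Y$ be of $K3^{[n]}$-type. For all $m$ and $j$ there is an algebraic
surjection
\[
\Phi:\;V=\bigoplus_s P^{\otimes r_s}\longrightarrow H^{2j}(Y^m,\Q),
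\]
where the sum is finite and $0\leq r_s\leq j$.
\end{lemma}

\pf Put $u=\ch(\cF)\sqrt{\mathrm{td}_\Sigma}\in H^*(\Sigma)\otimes H^*(M)$.
Let $\lambda$ be a linear form on $H^0(M)\oplus H^2(M)$, extended by zero
to the other degrees. By Grothendieck--Riemann--Roch, contracting
$\ch(\cE^2)-\ch(\cE^1)$ with $\lambda$ in the first factor gives
$\int_\Sigma y_\lambda u$, where $y_\lambda=(1\otimes\lambda)(u^\vee)$.

The classes $y_\lambda$ fill $H^*(\Sigma,\Q)$. Indeed, the degree two part
of $u$ defines Mukai's isomorphism $v^\perp\to H^2(M,\Q)$ (\cite{Yo}).
Therefore the classes $y_\lambda^\vee$ with $\lambda\in H^2(M)^*$ map
isomorphically onto $(v^\perp)^*$. The kernel of
$H^*(\Sigma,\Q)\to(v^\perp)^*$ is $\Q v$, and it is obtained from
$\lambda\in H^0(M)^*$.

The contractions of $\ch(\cE^2)$ lie in degrees $\geq4n-2$, which are
generated by $H^2(M)$ by the hard Lefschetz theorem. Replacing
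$\ch(\cE^1)$ by $\kappa$ multiplies the space of contractions by the
exponential of a class in $H^2(M)$. By Theorem \ref{kappa} (i), the algebra
$H^*(M)$ is thus generated by $H^2(M)$ and the homogeneous components of
the contractions of $\kappa$.

Transport this statement to $Y$, and identify $H^2(Y)^*$ with $H^2(Y)$ by
means of $h^{2n-2}$. We find that $H^*(Y)$ is generated by algebraic classes
and by the images of algebraic maps $P\to H^{2i}(Y)$ with $i\geq1$. A
monomial of degree $2j$ in the pullbacks of these generators to $Y^m$ has at
most $j$ factors of the second kind. \epf

\section{Reduction modulo $p$.}

Let $p$ be any prime and $K$ a finite extension of $\Q_p$, with ring of
integers $\cO$, maximal ideal $\m$ and residue field $k$. We fix an
abstract isomorphism $\bar K\cong\C$. Any finite collection of complex
varieties and morphisms is then defined over a finite extension of $K$.
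We freely replace $K$ by such extensions.

\begin{definition}
Let $\cX$ be a smooth projective $\cO$-scheme, with a relatively ample
class $h$, such that $Y=\cX_{\bar K}$ is a hyperk\"ahler variety. We call
$X=\cX_{\bar k}$ a {\bf reduction} of $Y$, and $\cX$ a {\bf lift} of $X$.
\end{definition}

Nothing is assumed about the ramification of $K$, the degree of $h$, or the
Hodge numbers and deformations of $X$. For $\ell\neq p$ we identify the
$\ell$-adic cohomology of $X$ and $Y$ by specialization. This identification
takes algebraic classes on $Y$ to algebraic classes on $X$, and the same
holds for products of lifts.

Let $Z=X^m$ and $d=\dim Z$. We denote the sum of the pullbacks of $h$ to $Z$
again by $h$. A {\bf Tate class} is an element of $H^{2j}(Z,\Q_\ell(j))$
fixed by an open subgroup of the Galois group. For $2j\leq d$, write the
Lefschetz decomposition of a class of degree $2j$ as $x=\sum h^ix_i$, and put
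\[
Q(x,y)=\sum_i(-1)^{j-i}\int_Z x_i\,y_i\,h^{d-2j+2i}.
\]

\begin{definition}\label{conj}
For $2j\leq d$, we say that $Z$ {\bf satisfies the cycle conjectures in
codimension $j$} if the following hold for every $\ell\neq p$.

(a) In codimensions $j$ and $d-j$, the Tate classes are $\Q_\ell$-linear
combinations of algebraic classes (the Tate conjecture).

(b) In these codimensions, numerical and homological equivalence coincide.

(c) The form $Q$ is positive definite on the algebraic classes of
codimension $j$ (the Hodge standard conjecture for $h$).
\end{definition}

Let $F$ be the Frobenius acting on $P_\ell\subset H^2(X,\Q_\ell(1))$, and
let $\Lambda$ be the set of its eigenvalues other than $1$. These are
algebraic numbers independent of $\ell$. After extending $K$, they generate
a torsion-free group, and we assume this from now on.

\begin{definition}
We say that $X$ {\bf has no relations of length $\leq j$} if every sequence
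of at most $j$ elements of $\Lambda$ with product $1$ can be arranged in
pairs $(\alpha,\alpha^{-1})$. This always holds for $j\leq2$.
\end{definition}

Our main results are the following. Here $\rho$ is the geometric Picard
number.

\begin{theorem}\label{div}
Let $Y$ be a hyperk\"ahler variety of any deformation type with
$\rho(Y)\geq2$. Then every reduction of $Y$ satisfies the Tate conjecture
for divisors.
\end{theorem}

\begin{theorem}\label{main}
Let $X$ be a reduction of a variety of $K3^{[n]}$-type.

(i) If $\rho(X)\geq2$, then $X$ satisfies the Tate conjecture for divisors.

(ii) Suppose that $X$ satisfies the Tate conjecture for divisors. Then all
powers of $X$ satisfy the cycle conjectures in codimensions $\leq2$. More
generally, they satisfy them in codimension $j$ whenever $X$ has no
relations of length $\leq j$.
\end{theorem}

\begin{corollary}\label{four}
A reduction $X$ of a fourfold of $K3^{[2]}$-type with $\rho(X)\geq2$
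satisfies the cycle conjectures in all codimensions. $\blacksquare$
\end{corollary}

For K3 surfaces, the Tate conjecture is a theorem of Nygaard--Ogus, Maulik,
Charles, Madapusi Pera, Kim--Madapusi Pera and Ito--Ito--Koshikawa
(\cite{NO}, \cite{Ma}, \cite{C1}, \cite{MP}, \cite{KM}, \cite{IIK1}).
Charles also proved it for divisors on reductions of hyperk\"ahler varieties
with $b_2>5$. He assumes that $K$ is unramified, that $p>2n$, and that $p$
divides neither the degree nor the discriminant of the primitive lattice
(\cite{C1}). In \cite{C2} he used higher-dimensional symplectic varieties
to treat K3 surfaces with $\rho\geq2$ in any characteristic.
The closest precedents of Theorem \ref{main} (ii) are the results of
Ito--Ito--Koshikawa on squares of K3 surfaces (\cite{IIK1}, \cite{IIK2}),
which specialize isogenies from CM lifts, and those of Zarhin on powers of
ordinary K3 surfaces (\cite{Z}).

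Our proof does not extend the period map to characteristic $p$ and does not
use $p$-adic Hodge theory. This is why no restriction on $p$ appears.

\section{The isogenous lifts.}

A variety which is $p$-adically close to $Y$ has the same reduction as $Y$.
We show that many varieties isogenous to $Y$ are close to $Y$. The source of
these isogenies is Tate's finiteness argument (\cite{T1}), in the
group-theoretic form used by Kisin and Madapusi Pera (\cite{K2}, \cite{MP}).
We run it over $\cO/\m^N$ instead of $k$.

If $F$ is diagonalizable over $\Q_\ell$, we write $P_\alpha$ for its
eigenspaces and put $T=\bigoplus_{\alpha\in\Lambda}P_\alpha$. Then
$P_\ell=P_1\oplus T$, and $P_1$ is the space of Tate classes in $P_\ell$.
The centralizer of $F$ in $SO(P_\ell)$ is
\[
C=SO(P_1)\times\prod_{\{\alpha,\alpha^{-1}\}\subset\Lambda}GL(P_\alpha).
\]

\begin{theorem}\label{lifts}
Let $X$ be a reduction of a hyperk\"ahler variety $Y$ with $b_2\geq4$.
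After extending $K$, there are a prime $\ell\neq p$ such that $F$ is
diagonalizable over $\Q_\ell$, and a subgroup $\Gamma\subset C$ with the
following properties.

(i) For each $\gamma\in\Gamma$ there are a lift of $(X,h)$, whose generic
fibre $Y'$ is a deformation of $Y$, and an isogeny
$\psi:H^2(Y',\Q)\to H^2(Y,\Q)$ preserving $h$, such that $\psi$ specializes
to $\gamma$ on $P_\ell$.

(ii) For any field embedding $\Q_\ell\hookrightarrow\C$, the group $\Gamma$
is relatively compact in $SO(P_\ell\otimes\C)$.

(iii) $\Gamma$ and $C$ span the same $\Q_\ell$-subalgebra of
$\End(P_\ell)$.
\end{theorem}

The proof occupies the rest of this section. We start with a standard lemma
on small discs; compare \cite{MaP}.

\begin{lemma}\label{disc}
Let $B$ be a smooth $K$-variety of dimension $e$ and $b\in B(K)$. Let $\cW$
be a separated $\cO$-scheme of finite type, and $f:B\to\cW_K$ a morphism
with $f(b)\in\cW(\cO)$. Put $R=\cO[[t_1,\dots,t_e]]$. There is a morphism
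$\delta:\Spec R[1/p]\to B$ with $\delta(0)=b$, such that $\delta(\m^{\oplus e})$
is a neighbourhood of $b$ in $B(K)$ and $f\circ\delta$ extends to
$\Spec R\to\cW$.
\end{lemma}

\pf We may assume that $\cW$ and $B$ are affine, and choose \'etale
coordinates $t_i$ on $B$ centred at $b$. By the implicit function theorem,
regular functions on $B$ are convergent power series in the $t_i$. Consider
finitely many generators of the coordinate rings of $B$ and $\cW$. After
substituting $p^Nt_i$ for $t_i$ with $N$ large, all their non-constant
coefficients lie in $\cO$. For the generators coming from $\cW$, the constant
terms lie in $\cO$ by assumption. \epf

Let $\cO^\ur$ be the ring of integers of the maximal unramified extension of
$K$, and put $R^\ur=R\otimes_\cO\cO^\ur$. This is a strictly henselian local
domain. Finite \'etale covers and lisse sheaves on $\cW$ therefore become
constant on $\Spec R^\ur$. The resulting identification of their fibres at
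two points of $\m^{\oplus e}$ is the one given by specialization. Since
$\Spec R^\ur[1/p]$ is connected, we obtain:
\begin{equation}\label{const}
\parbox{0.84\textwidth}{subcovers of these covers, and morphisms between
these sheaves, which are defined only over $B$ are also constant along
$\delta$.}
\end{equation}

\pf[Proof of Theorem \ref{lifts}]

\medskip\noindent{\bf Step 1: the Kuga--Satake map} (\cite{D2}).
Let $G=GSpin(P)$. The Clifford algebra of $P$ gives an embedding of Shimura
data $G\hookrightarrow GSp$, both with reflex field $\Q$. Let $U'_p$ be the
stabilizer of a lattice in the symplectic space. By \cite{K1}, Lemma 2.1.2,
there are neat compact open subgroups $U\subset G(\mathbb A_f)$ and
$U'=U'_pU'^{\,p}\subset GSp(\mathbb A_f)$, with $U\subset U'$, for which the
map of Shimura varieties is a closed embedding. It is defined over $\Q$ for
the canonical models (\cite{D1}). We thus have a closed embedding
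\[
S:=Sh_U(G)\hookrightarrow\cA_\Q .
\]
Here $\cA$ is the quasi-projective $\Z_{(p)}$-scheme parametrizing abelian
schemes with a polarization of a fixed degree and a level $U'^{\,p}$
structure. The variety $S$ is smooth. The representation $G\to SO(P)$ defines
a variation of Hodge structures $\cP$ on $S_\C$ and lisse sheaves $\cP_\ell$
on $S$.

Replace $h$ by a large multiple and embed $\cX$ by the complete linear system.
Let $\cH$ be the open part of the Hilbert scheme over $\cO$ which parametrizes
smooth subschemes with the same Hilbert polynomial. Polarized deformations
of $Y$ are unobstructed and satisfy local Torelli (\cite{B}). So $\cH_\C$ is
smooth at $[Y]$, and the period map is a submersion there.

Take a smooth connected Zariski neighbourhood of $[Y]$ in $\cH_\C$. On a
connected finite \'etale cover $B$ of it, the monodromy lies in the arithmetic
group which uniformizes a component of $S_\C$. We obtain a period map
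\[
\pi:B\to S_\C
\]
and an isometry $\theta$ between $\pi^*\cP$ and the primitive second cohomology
of the family, twisted by $\Q(1)$. The map $\pi$ is algebraic (\cite{Bo}).
Choose $b\in B$ over $[Y]$ and shrink $B$ so that $\pi$ is smooth. After
extending $K$, the data $B$, $b$, $\pi$ and $B\to\cH$ are defined over $K$.
Put $x=\pi(b)\in S(K)$.

\medskip\noindent{\bf Step 2: the prime $\ell$.}
Choose $\ell\neq p$ which splits completely in a number field containing
$\Lambda$ and $\sqrt{\pm\det q|_P}$. We take it so large that $q$ has maximal
Witt index on $P_\ell$, and that $U=U_\ell U^\ell$ and
$U'=U'_\ell U'^{\,\ell}$.

Since $\pi$ is dominant onto a component, the monodromy group of $B_\C$ has
finite index in an arithmetic subgroup of $SO(P)$. As $\dim P\geq3$, it is
absolutely irreducible by Borel density. So $\pm\theta$ are the only isometries
between the two $\ell$-adic sheaves on $B_{\bar K}$. After a quadratic extension
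of $K$, the map $\theta$ is an isomorphism of lisse sheaves on $B$.

Passing to infinite level at $\ell$ gives a pro-\'etale $U_\ell$-torsor
$S_\infty\to S$ and a pro-\'etale $U'_\ell$-torsor $\cA_\infty\to\cA$. The
first is a subtorsor of the restriction of the second. The group $G(\Q_\ell)$
acts compatibly on the right on $S_\infty$ and on the $\Z_{(p)}$-scheme
$\cA_\infty$.

Choose $\tilde x\in S_\infty(\bar K)$ over $x$. It defines a Galois
representation with values in $U_\ell$, which is the representation on the
Tate module of the abelian variety $A$ given by $x$. Its image in $SO(P_\ell)$
is unramified, because $\cX$ is smooth and proper. So inertia acts by scalars,
and these are $\pm1$ because they preserve the Weil pairing. After another
quadratic extension, $A$ has good reduction by the N\'eron--Ogg--Shafarevich
criterion. Thus
\[
x\in\cA(\cO),\qquad\tilde x\in\cA_\infty(\cO^\ur),\qquad
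\sigma(\tilde x)=\tilde x\varphi,
\]
where $\sigma$ is the Frobenius of $\cO^\ur/\cO$ and $\varphi\in U_\ell$.

We use $\tilde x$ and $\theta$ to identify the standard representation of
$G(\Q_\ell)$ with $P_\ell$. The element $\varphi$ is semisimple, being the
Frobenius of an abelian variety, and its image in $SO(P_\ell)$ is $F^{\pm1}$.
Hence $F$ is diagonalizable over $\Q_\ell$. The space $T$ is hyperbolic, so
$P_1$ has maximal Witt index. It follows that $C$ is the group of points of a
split connected reductive group.

Let $\tilde C\subset G(\Q_\ell)$ be the preimage of $C$. It surjects onto $C$,
because the kernel of $G\to SO(P)$ is $\mathbb G_m$. It is also the centralizer
of $\varphi$: the commutator with $\varphi$ takes values in $\{\pm1\}$ on the
underlying algebraic group, which is connected.

\medskip\noindent{\bf Step 3: the group $\Gamma$.}
The set $\Omega=S(K)\cap\cA(\cO)$ is compact. The congruence classes modulo the
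powers of $\m$ form a basis of its topology. If $s,s'\in\Omega$ are congruent
modulo $\m^N$, then congruence modulo $\m^N$ defines a bijection between the
fibres of $\cA_\infty(\cO^\ur)$ over $s$ and $s'$. It agrees with the
bijection defined by congruence modulo $\m$.

Apply Lemma \ref{disc} and (\ref{const}) to $S\to\cA$ at each point of
$\Omega$. By compactness, for all large $N$:
\begin{equation}\label{match}
\parbox{0.84\textwidth}{if $s,s'\in\Omega$ are congruent modulo $\m^N$, this
bijection matches the fibres of $S_\infty$ over $s$ and $s'$.}
\end{equation}
Apply Lemma \ref{disc} also to $B\to\cH\times\cA$ at $b$, obtaining a disc
$\delta$. Since $\pi$ is smooth, it is open on $K$-points. So for all large $N$:
\begin{equation}\label{open}
\parbox{0.84\textwidth}{every $s\in\Omega$ congruent to $x$ modulo $\m^N$
equals $\pi(\delta(t))$ for some $t\in\m^{\oplus e}$.}
\end{equation}
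Fix $N\geq1$ satisfying both conditions. Put
\[
\tilde\Gamma=\{g\in\tilde C\;|\;\tilde xg\equiv\tilde x\bmod\m^N\},
\]
and let $\Gamma$ be the image of this group in $C$.

For $g\in\tilde C$, let $x_g$ be the image of $\tilde xg$ in $S$. We have
$\sigma(\tilde xg)=\tilde xg\varphi$ with $\varphi\in U_\ell$, so
$x_g\in\Omega$. Suppose that $x_g\equiv x_{g'}$ modulo $\m^N$. By
(\ref{match}), $\tilde xg\equiv\tilde xg'u$ for some $u\in U_\ell$. Applying
$\sigma$ gives $\tilde xg'u\varphi\equiv\tilde xg'\varphi u$. The group
$U'_\ell$ acts freely, so $u\in\tilde C$. Therefore
$g'ug^{-1}\in\tilde\Gamma$. Since $\cA(\cO/\m^N)$ is finite, the double quotient
$\tilde\Gamma\backslash\tilde C/(\tilde C\cap U_\ell)$ is finite. In particular,
\begin{equation}\label{cocompact}
C=\Gamma D\quad\text{for a compact subset }D\subset C.
\end{equation}

\medskip\noindent{\bf Step 4: proof of (i).}
Let $g\in\tilde\Gamma$ have image $\gamma$. By (\ref{open}),
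$x_g=\pi(\delta(t))$ for some $t$. The point $\delta(t)$ defines an $\cO$-point
of $\cH$ with the same reduction as $\delta(0)$. This is a lift of $(X,h)$,
and its generic fibre $Y'$ is a deformation of $Y$.

A complex point of $S_\infty$ is represented by a pair $(z,a)$, where $z$ is a
Hodge structure on $P$ and $a\in G(\mathbb A_f)$. The fibre of $\cP$ is
$(P,z)$, and the trivialization of $\cP_\ell$ is given by $a_\ell$.
Translation by $g$ keeps $z$ and replaces $a$ by $ag$. So there is a rational
Hodge isometry $\psi:\cP_{x_g}\to\cP_x$ which becomes $\gamma$ in the
trivializations $\tilde xg$ and $\tilde x$. Using $\theta$ and setting
$\psi(h)=h$, we regard it as an isogeny from $Y'$ to $Y$.

It remains to compare these trivializations with specialization. The point
$\tilde x$ extends to a section of $\cA_\infty$ over $\Spec R^\ur$. By
(\ref{const}), this section lies in $S_\infty$ over $\Spec R^\ur[1/p]$. Its
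value at $t$ is the unique point over $x_g$ congruent to $\tilde x$ modulo
$\m$, which is $\tilde xg$. This section trivializes $\cP_\ell$ along the
disc, and specialization to $X$ trivializes the cohomology of the family. In
these trivializations $\theta$ is constant, since $\Spec R^\ur[1/p]$ is
connected. Hence $\psi$ specializes to $\gamma$.

\medskip\noindent{\bf Step 5: proof of (ii).}
Let $E=\End(A_{\bar k})\otimes\Q$, with its Rosati involution $\dagger$. By the
moduli description of $\cA_\infty$, the congruence
$\tilde xg\equiv\tilde x$ modulo $\m$ implies that $g$ is the action on the Tate
module of some $u\in E^\times$ with $u^\dagger u\in\Q^\times$. Let $I$ be the
Zariski closure over $\Q$ of the group generated by these $u$ and by
$\Q^\times$. The Rosati involution is positive, so $I(\R)/\R^\times$ is compact.

The action on the Tate module maps $I_{\Q_\ell}$ into $G_{\Q_\ell}$. Extending
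scalars along $\Q_\ell\hookrightarrow\C$ gives a continuous homomorphism
$I(\C)\to SO(P_\ell\otimes\C)$ which is trivial on scalars. The group $\Gamma$
lies in the image of $I(\R)$, and this image is compact.

\medskip\noindent{\bf Step 6: proof of (iii).}
The group $\Gamma$ acts semisimply by (ii), and $C$ acts semisimply because it
is reductive. By the double commutant theorem, it suffices to show that any
$w\in\End(P_\ell)$ commuting with $\Gamma$ commutes with $C$. By
(\ref{cocompact}), the conjugates of $w$ under $C$ form a bounded set. A vector
with bounded orbit under a split torus has weight zero. So $w$ commutes with
all split maximal tori of $C$. Their union is Zariski dense, since $C$ is
split, connected and reductive. This proves Theorem \ref{lifts}. \epf

\section{Proofs of the main theorems.}

Let $\ell$ and $\Gamma$ be as in Theorem \ref{lifts}. It is enough to work
with this $\ell$. Indeed, by \cite{T2}, Theorem 2.9, the Tate conjecture
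together with the equality of numerical and homological equivalence in
codimension $j$ is equivalent to a statement independent of $\ell$: over each
finite field of definition, the numerical rank in codimension $j$ equals the
order of the corresponding pole of the zeta function. This statement is
symmetric in $j$ and $d-j$. For divisors, numerical and homological equivalence
are known to agree.

\begin{claim}\label{orbit}
Let $a\in P_\ell$ be a non-zero algebraic class on $X$. Then $\Gamma a$ spans
$P_1$.
\end{claim}

\pf We have $a\in P_1$, and $q(a,a)<0$ by (\ref{fujiki}) and the Hodge index
theorem. By Theorem \ref{lifts} (iii), it suffices to show that $SO(P_1)a$
spans $P_1$. If $\dim P_1\neq2$, the representation is irreducible. If
$\dim P_1=2$, its only invariant lines are isotropic. \epf

\pf[Proof of Theorem \ref{div}] Since $\rho(Y)\geq2$, we have $b_2\geq4$, and
$P$ contains a non-zero rational class $a$ of type $(1,1)$. Let
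$\gamma\in\Gamma$, and take $Y'$ and $\psi$ from Theorem \ref{lifts} (i). The
class $\psi^{-1}(a)$ is algebraic on $Y'$ by the Lefschetz $(1,1)$-theorem.
Its specialization $\gamma^{-1}a$ is therefore algebraic on $X$. By Claim
\ref{orbit}, these classes span $P_1$. \epf

\pf[Proof of Theorem \ref{main} (i)] By Theorems \ref{isog} and \ref{lifts}
(i), every $\gamma\in\Gamma$ is induced by a cycle on $X\times X$. So $\Gamma$
preserves algebraic classes. If $\rho(X)\geq2$, Claim \ref{orbit} applies. \epf

\pf[Proof of Theorem \ref{main} (ii)] Take
$\Phi:V\to H^{2j}(Y^m,\Q)$ from Lemma \ref{gen}. Equip $V$ with the form
$Q_V=\bigoplus_s(-q)^{\otimes r_s}$. We regard $V_\ell$ as a summand of the
cohomology of $\coprod_sX^{r_s}$. By (\ref{fujiki}) and Theorem \ref{lef},
both $Q_V$ and $Q$ are computed by intersection numbers with fixed cycles. In
particular, their values on algebraic classes are rational and independent of
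$\ell$.

\medskip\noindent{\bf Step 1: Tate classes.}
Let $N_1\subset P_1$ be the $\Q$-space of algebraic classes. By assumption,
$P_1=N_1\otimes\Q_\ell$. Subtracting from $q^{-1}$ its component in
$P_1\otimes P_1$, we see that its component $q_T^{-1}\in T\otimes T$ is
algebraic. Hence the tensors
\[
t_\gamma=(\gamma\otimes1)\,q_T^{-1},\qquad\gamma\in\Gamma,
\]
are algebraic. The spaces $P_\alpha$, $\alpha\in\Lambda$, are absolutely
irreducible and pairwise non-isomorphic representations of $C$. By Theorem
\ref{lifts} (iii), the restrictions $\gamma|_T$ therefore span
$\bigoplus_\alpha\End(P_\alpha)$. Equivalently, the $t_\gamma$ span
$\bigoplus_\alpha P_\alpha\otimes P_{\alpha^{-1}}$.

Let $N_V\subset V_\ell$ be the $\Q$-span of all tensor products of elements of
$N_1$ and tensors $t_\gamma$, with the factors permuted arbitrarily. It consists
of algebraic classes. The Tate classes in $P_\ell^{\otimes r}$ form the sum of
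the spaces $P_{\alpha_1}\otimes\dots\otimes P_{\alpha_r}$ with
$\alpha_1\cdots\alpha_r=1$. There are no relations of length $\leq j$, so
$N_V$ spans all Tate classes in $V_\ell$.

Frobenius is semisimple on $V_\ell$, and $\Phi$ is surjective and commutes with
a power of Frobenius. Hence $\Phi(N_V)$ spans all Tate classes in
$H^{2j}(X^m,\Q_\ell(j))$. This proves the Tate conjecture in codimension $j$.

\medskip\noindent{\bf Step 2: positivity on $N_V$.}
Fix $\Q_\ell\hookrightarrow\C$. Every compact subgroup of a complex orthogonal
group preserves a real form on which the quadratic form is positive definite.
By Theorem \ref{lifts} (ii), $T\otimes\C$ has a $\Gamma$-stable real form
$T_\R$ on which $-q$ is positive definite. By the Hodge index theorem, $-q$ is
then positive definite on
\[
P^+=(N_1\otimes\R)\oplus T_\R.
\]
Each $t_\gamma$ lies in $T_\R\otimes T_\R$, so
$N_V\subset\bigoplus_s(P^+)^{\otimes r_s}$. Thus $Q_V$ is positive definite
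on $N_V$.

A rational Gram matrix is non-degenerate over $\Q$ if and only if it is so over
$\Q_\ell$. It follows that $N_V\otimes\Q_\ell$ maps isomorphically onto the
space of Tate classes. An algebraic class in $V_\ell$ pairs rationally with
$N_V$, so it belongs to $N_V$.

\medskip\noindent{\bf Step 3: positivity on $X^m$.}
Over $\C$, the forms $Q_V$ and $Q$ are polarizations, by the Hodge--Riemann
relations. Define $\varepsilon\in\End(V)$ by
\[
Q_V(\varepsilon v,w)=Q(\Phi v,\Phi w).
\]
It is algebraic, because $\Phi$, $Q$ and $q^{-1}$ are. It is self-adjoint and
non-negative for the Hodge metric of $V$. Hence its eigenvalues are real and
non-negative, and $\ker\varepsilon=\ker\Phi$.

By Step 2, the specialization of $\varepsilon$ preserves $N_V$. On
$N_V\otimes\R$ it is self-adjoint for the positive form $Q_V$. It is killed by
the minimal polynomial of $\varepsilon$, so its eigenvalues are non-negative.
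Therefore $Q(\Phi v,\Phi v)\geq0$ for $v\in N_V$. Equality implies
$\varepsilon v=0$, that is, $\Phi v=0$.

So $Q$ is positive definite on $\Phi(N_V)$. As in Step 2, $\Phi(N_V)$ contains
all algebraic classes of codimension $j$. This proves (c) of Definition
\ref{conj}. Finally, by Theorem \ref{lef}, $Q(x,x)$ is the intersection number
of an algebraic class $x$ with another algebraic class. If $x$ is numerically
trivial, then $Q(x,x)=0$ and so $x=0$. This proves (b). \epf

\section{Implications.}

\noindent{\bf 5.1 K3 surfaces.}
The following known theorem now has a proof which treats all characteristics
and all heights at once. It uses only Theorem \ref{div}, and so does not depend
on Theorems \ref{isog}--\ref{kappa}.

\begin{corollary}
Every K3 surface $\Sigma$ over a finite field satisfies the Tate conjecture.
\end{corollary}

\pf By \cite{D3}, $\Sigma$ lifts to characteristic zero together with an ample
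line bundle. Its point in a suitable Hilbert scheme over $\Z_p$ is thus in the
closure of the generic fibre. So $\Sigma$ lifts over some $\cO$. The relative
Hilbert square of this lift is smooth and projective. Its generic fibre is
hyperk\"ahler and has Picard number at least two, because of the exceptional
divisor. By Theorem \ref{div}, $\Sigma^{[2]}$ satisfies the Tate conjecture for
divisors. The space $H^2(\Sigma)$ is a summand of $H^2(\Sigma^{[2]})$, and the
inclusion and the projection are algebraic. \epf

\noindent{\bf 5.2 Cubic fourfolds.}
The Tate conjecture for a smooth cubic fourfold over a finite field is known
for $p\geq5$ by \cite{C1}, and for odd $p$ by \cite{MP}.

\begin{corollary}
Let $W$ be a smooth cubic fourfold over a finite field, and $X$ its variety of
lines. If $p=2$, assume that the algebraic classes in $H^4(W_{\bar k})$ have
rank at least two. Then $X$ satisfies the cycle conjectures in all
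codimensions, and $W\times W$ satisfies the Tate conjecture.
\end{corollary}

\pf Lift the equation of $W$. The relative variety of lines is smooth
(\cite{AK}), and its generic fibre is of $K3^{[2]}$-type (\cite{BD}). By
\cite{BD}, the incidence correspondence gives an algebraic isomorphism
$H^4(W)\to H^2(X)$. Its transpose, composed with multiplication by $h^2$, is an
algebraic isomorphism in the other direction.

So $X$ satisfies the Tate conjecture for divisors, by \cite{MP} for odd $p$ and
by Theorem \ref{main} (i) for $p=2$. Now apply Theorem \ref{main} (ii) to $X$
and $X^2$. It shows that the Tate classes in $H^4(W)$ and in
$H^4(W)\otimes H^4(W)$ are spanned by algebraic ones. The other cohomology
groups of $W$ are spanned by powers of the hyperplane class. \epf

\noindent{\bf 5.3 Number fields.}
Let $Y$ be a variety of $K3^{[n]}$-type defined over a number field contained
in $\C$. For each finite place, the isomorphism $\bar K\cong\C$ can be chosen
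compatibly with this inclusion. The hypotheses of Charles recalled in Section 2
hold at all but finitely many places. Theorem \ref{main} therefore gives the
following.

\begin{corollary}
At all but finitely many places, all powers of the reduction of $Y$ satisfy the
cycle conjectures in codimensions $\leq2$. If $\rho(Y)\geq2$, this holds at
every place where $Y$ has a smooth projective model. $\blacksquare$
\end{corollary}

\noindent{\bf 5.4 Higher codimension.}
Fix a $p$-adic valuation $\nu$ on $\bar\Q$. The next argument is Zarhin's
(\cite{Z}).

\begin{corollary}
Let $X$ be a reduction of a variety of $K3^{[n]}$-type which satisfies the Tate
conjecture for divisors. Suppose that at most one element of the set $\Lambda$
has positive valuation; its multiplicity as an eigenvalue may be arbitrary.
Then all powers of $X$ satisfy the cycle conjectures in all codimensions. This
includes the cases where $H^2(X)$ is ordinary or supersingular.
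\end{corollary}

\pf The set $\Lambda$ is stable under Galois conjugation and inversion. Its
elements are units outside $p$, have all complex absolute values $1$, and are
not roots of unity. By Kronecker's theorem, each $\alpha\in\Lambda$ has a
conjugate of non-zero valuation. Since $\alpha^{-1}$ is conjugate to $\alpha$,
some conjugate of $\nu$ is positive on $\alpha$. By the hypothesis, this
valuation vanishes on $\Lambda\setminus\{\alpha^{\pm1}\}$. So $\alpha$ and
$\alpha^{-1}$ occur equally often in any product equal to $1$, and Theorem
\ref{main} (ii) applies for all $j$. \epf

\noindent{\bf Remark:} These results fall short of the full Tate conjecture for
$K3^{[n]}$-type in two ways. First, the method moves an existing class in
$h^\perp$ and cannot create the first one. When $\rho(X)=1$ we therefore depend
on earlier results for divisors. Second, a relation of length at least three
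gives Tate classes which are not invariant under $C$. Such classes cannot be
built from the tensors $t_\gamma$, and we do not prove that they are algebraic.

\begin{thebibliography}{IIK2}
\small

\bibitem[AK]{AK} A. Altman, S. Kleiman, {\em Foundations of the theory of Fano
schemes}, Compositio Math. 34 (1977).

\bibitem[B]{B} A. Beauville, {\em Vari\'et\'es k\"ahleriennes dont la premi\`ere
classe de Chern est nulle}, J. Diff. Geom. 18 (1983).

\bibitem[BD]{BD} A. Beauville, R. Donagi, {\em La vari\'et\'e des droites d'une
hypersurface cubique de dimension 4}, C. R. Acad. Sci. Paris 301 (1985).

\bibitem[Bo]{Bo} A. Borel, {\em Some metric properties of arithmetic quotients
of symmetric spaces and an extension theorem}, J. Diff. Geom. 6 (1972).

\bibitem[C1]{C1} F. Charles, {\em The Tate conjecture for K3 surfaces over
finite fields}, Invent. Math. 194 (2013).

\bibitem[C2]{C2} F. Charles, {\em Birational boundedness for holomorphic
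symplectic varieties, Zarhin's trick for K3 surfaces, and the Tate conjecture},
Ann. of Math. 184 (2016).

\bibitem[CM]{CM} F. Charles, E. Markman, {\em The standard conjectures for
holomorphic symplectic varieties deformation equivalent to Hilbert schemes of
K3 surfaces}, Compositio Math. 149 (2013).

\bibitem[D1]{D1} P. Deligne, {\em Travaux de Shimura}, S\'eminaire Bourbaki,
exp. 389 (1971).

\bibitem[D2]{D2} P. Deligne, {\em La conjecture de Weil pour les surfaces K3},
Invent. Math. 15 (1972).

\bibitem[D3]{D3} P. Deligne, {\em Rel\`evement des surfaces K3 en
caract\'eristique nulle}, Lecture Notes in Math. 868 (1981).

\bibitem[FF]{FF} S. Floccari, L. Fu, {\em On the Hodge conjecture for
hyper-K\"ahler varieties of generalized Kummer type of dimension divisible by
four}, arXiv:2610.31740.

\bibitem[IIK1]{IIK1} K. Ito, T. Ito, T. Koshikawa, {\em CM liftings of K3
surfaces over finite fields and their applications to the Tate conjecture},
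Forum Math. Sigma 9 (2021).

\bibitem[IIK2]{IIK2} K. Ito, T. Ito, T. Koshikawa, {\em The Hodge standard
conjecture for self-products of K3 surfaces}, J. Algebraic Geom. 34 (2025).

\bibitem[KM]{KM} W. Kim, K. Madapusi Pera, {\em 2-adic integral canonical
models}, Forum Math. Sigma 4 (2016).

\bibitem[K1]{K1} M. Kisin, {\em Integral models for Shimura varieties of abelian
type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[K2]{K2} M. Kisin, {\em Mod $p$ points on Shimura varieties of abelian
type}, J. Amer. Math. Soc. 30 (2017).

\bibitem[Kl]{Kl} S. Kleiman, {\em Algebraic cycles and the Weil conjectures},
in: Dix expos\'es sur la cohomologie des sch\'emas (1968).

\bibitem[MP]{MP} K. Madapusi Pera, {\em The Tate conjecture for K3 surfaces in
odd characteristic}, Invent. Math. 201 (2015).

\bibitem[M1]{M1} E. Markman, {\em Generators of the cohomology ring of moduli
spaces of sheaves on symplectic surfaces}, J. Reine Angew. Math. 544 (2002).

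\bibitem[M2]{M2} E. Markman, {\em The Beauville--Bogomolov class as a
characteristic class}, J. Algebraic Geom. 29 (2020).

\bibitem[M3]{M3} E. Markman, {\em Rational Hodge isometries of hyper-K\"ahler
varieties of $K3^{[n]}$ type are algebraic}, Compositio Math. 160 (2024).

\bibitem[Ma]{Ma} D. Maulik, {\em Supersingular K3 surfaces for large primes},
Duke Math. J. 163 (2014).

\bibitem[MaP]{MaP} D. Maulik, B. Poonen, {\em N\'eron--Severi groups under
specialization}, Duke Math. J. 161 (2012).

\bibitem[NO]{NO} N. Nygaard, A. Ogus, {\em Tate's conjecture for K3 surfaces of
finite height}, Ann. of Math. 122 (1985).

\bibitem[T1]{T1} J. Tate, {\em Endomorphisms of abelian varieties over finite
fields}, Invent. Math. 2 (1966).

\bibitem[T2]{T2} J. Tate, {\em Conjectures on algebraic cycles in $\ell$-adic
cohomology}, in: Motives, Proc. Sympos. Pure Math. 55, Part 1 (1994).

\bibitem[V]{V} M. Verbitsky, {\em Cohomology of compact hyperk\"ahler manifolds
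and its applications}, Geom. Funct. Anal. 6 (1996).

\bibitem[Yo]{Yo} K. Yoshioka, {\em Moduli spaces of stable sheaves on abelian
surfaces}, Math. Ann. 321 (2001).

\bibitem[Z]{Z} Yu. Zarhin, {\em The Tate conjecture for powers of ordinary K3
surfaces over finite fields}, J. Algebraic Geom. 5 (1996).

\end{thebibliography}

\end{document}
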